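\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
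\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1}.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Finite time wave collapse for the MMT model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that smooth solutions of the focusing Majda--McLaughlin--Tabak (MMT) model with deep-water dispersion, $i\partial_tu+D_x^{1/2}u=|u|^2u$, can blow up in finite time, both on the line and on the circle. Collapse in this equation has long been observed numerically, and it is central to the accepted picture of MMT turbulence. Our solutions concentrate an explicit profile at one point, faster than any power of the remaining time. They leave behind a smooth state, which can be chosen in a dense set of even functions. As a consequence, weak solutions with smooth data need not be unique and need not conserve energy.
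\end{abstract}

\maketitle

\section{Introduction}

This paper is about the formation of singularities in the initial value problem (IVP) for the Majda--McLaughlin--Tabak (MMT) model \cite{MMT}
\begin{equation}\label{MMTgen}
i\partial_tu+D_x^\alpha u=\kappa D_x^\beta\big(|D_x^\beta u|^2D_x^\beta u\big),\qquad x\in\M,\quad t\in\R.
\end{equation}
Here $\M$ is $\R$ or $\T=\R/2\pi\mathbb Z$, the operator $D_x^\alpha$ has symbol $|\xi|^\alpha$, and $\kappa=\pm1$. Smooth solutions conserve the mass and the energy
\[
M(u)=\int|u|^2\,dx,\qquad E(u)=\int\Big(|D_x^{\alpha/2}u|^2-\frac\kappa2|D_x^\beta u|^4\Big)dx.
\]
For $1<\alpha\le2$ and a range of $\beta$, Panthee, Patterson and Wang \cite{PPW1} developed the local theory on the line, and obtained global solutions for the defocusing sign $\kappa=-1$. They treat the circle in \cite{PPW2}.

The model was designed to test wave turbulence theory. This requires nontrivial four-wave resonances, hence $\alpha<1$, and the usual choice is the exponent $\alpha=\frac12$ of gravity waves. The standard focusing example is
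\begin{equation}\label{MMT}
i\partial_tu+D_x^{1/2}u=|u|^2u.
\end{equation}
Simulations of \eqref{MMT} display \emph{wave collapses}, in which the amplitude appears to diverge at a point in finite time. These events are one of the main explanations offered for the departure of the model from the kinetic predictions \cite{CMMT,ZDP,ZGPD}. They also underlie the recent numerical work of Ruffenach \cite{Ru} on anomalous dissipation and loss of predictability for \eqref{MMT} on $\T$. See \cite{KSM} for further computations.

We know of no proof that a smooth solution of \eqref{MMT} ever becomes singular. The virial arguments for the fractional nonlinear Schr\"odinger equation (NLS) in \cite{BHL,ND} need $\alpha>1$. The blow-up results of \cite{KLR,Pa} are for the half-wave equation, $\alpha=1$. When $\alpha<1$, the localised virial functional, which involves half a derivative, is no longer controlled by the energy. As noted in \cite{Ru}, equation \eqref{MMT} is not covered by these methods.

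\subsection{Main results}
Equation \eqref{MMT} is energy critical. On the line it has the stationary solutions \cite{Li}
\begin{equation}\label{bubble}
W_\zeta(x)=\frac{c_0\,\zeta}{(|\zeta|^8+x^2)^{1/4}},\qquad \zeta\in\C\setminus\{0\},\qquad c_0^2=\sqrt2\,\frac{\Gamma(3/4)}{\Gamma(1/4)}.
\end{equation}
They have height $c_0|\zeta|^{-1}$, width $|\zeta|^4$, infinite mass, and energy $E_*=\pi c_0^4/2$. Fix an even function $\chi\in C_c^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Functions supported in $(-2,2)$ are viewed both on $\R$ and on $\M$. We write $H^\infty=\bigcap_sH^s$.

\begin{theorem}\label{main}
Let $\M=\R$ or $\M=\T$. There is a set of even functions $u^*\in H^\infty(\M)$, dense in the even subspace of $H^{1/2}(\M)$, for which the following holds. There exist $T>0$, a solution
\[
u\in C^\infty\big([-T,0)\cup(0,T];H^\infty(\M)\big)
\]
of \eqref{MMT}, and a function $\zeta(t)\ne0$ with $\zeta(t)=O(|t|^N)$ for every $N$, such that
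\begin{equation}\label{conv}
\lim_{t\to0}\big\|u(t)-\chi W_{\zeta(t)}-u^*\big\|_{H^{1/2}\cap L^\infty}=0.
\end{equation}
Moreover $M(u)=M(u^*)$ and $E(u)=E(u^*)+E_*$. In particular, the solution with the smooth datum $u(-T)$ blows up in finite time, and
\[
\lim_{t\to0}|t|^N\|u(t)\|_{L^\infty}=\infty\qquad\text{for every }N.
\]
\end{theorem}

Thus \eqref{MMT} is not globally well-posed in any Sobolev space of high regularity, even for data of small mass. The theorem has two further consequences for the IVP.

\begin{corollary}\label{cor}
Let $\M=\R$ or $\M=\T$.
\begin{itemize}
\item[(i)] Let $s<\frac14$ and $\tau>0$. The even data in $H^\infty$ whose solutions blow up before time $\tau$ are dense in the even subspace of $H^s$.
\item[(ii)] There are two distinct distributional solutions of \eqref{MMT} in $C_tL^2_x\cap L_t^\infty H_x^{1/4}$ with the same datum in $H^\infty$. Both conserve mass, and both are smooth except at one instant. Away from that instant the first has constant energy, while the energy of the second drops by exactly $E_*$.
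\end{itemize}
\end{corollary}

\begin{remark}
Our solutions stay bounded in the energy space $H^{1/4}$, so the blow-up is of type II. We do not claim that they are stable. The collapses computed in \cite{Ru} are close to self-similar. We do not construct that regime, and we do not decide whether negative energy forces blow-up.
\end{remark}

\subsection{The method and earlier work}
Let $z$ be the smooth solution with $z(0)=u^*$. The mass of $W_\zeta$ diverges logarithmically, and because of this the bubble responds to $z$ according to the approximate law
\[
\zeta'(t)\log\frac1{|\zeta(t)|}\approx \mathrm{const}\cdot z(t,0).
\]
We choose $u^*$ so that $z(t,0)$ vanishes to infinite order at $t=0$, in a regular way. A time derivative then costs less than any power of $|\zeta|^{-1}$, and the equation can be solved to all orders in $|\zeta|$. This is what yields smooth data. To pass to an exact solution, we show that the linearised flow, apart from one unstable direction, grows at most like a power of $|\zeta|^{-1}$.

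Several ingredients have a history. Blow-up with prescribed radiation goes back to Bourgain and Wang \cite{BW}, and bubbles driven by radiation appear in \cite{Je,JLR,KKO}. The alternation of elliptic and dispersive corrections follows Krieger, Schlag and Tataru \cite{KST} and Perelman \cite{Pe}. For type II blow-up of the energy-critical NLS on $\R^3$, see Schmid \cite{Sc} and Kim \cite{Ki}. A nonlocal modulation equation with a logarithmic kernel, like ours, was used for the harmonic map flow by D\'avila, del Pino and Wei \cite{DPW}. The final compactness argument is due to Merle \cite{Me}.

The main difficulty particular to \eqref{MMT} lies in the linear estimate. Virial corrections to the energy are unavailable, for the reason given above. The troublesome terms in the energy identities have the form $\int c_1\,dc_2$, where $c_1,c_2$ are local averages of the solution and their derivatives are too large to be estimated directly. We show that the divergent mass of the bubble makes $c_1,c_2$ H\"older continuous of order $\frac12$ in time, with a logarithmic gain. The square of that gain is summable over dyadic scales, so the integral can be bounded by the method of Young \cite{Yo}.

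\medskip\noindent
{\bf Organisation of the paper:} Section \ref{sec2} fixes the notation, states three propositions, and deduces Theorem \ref{main} and Corollary \ref{cor} from them. The propositions concern the radiation, the approximate solution and the linearised flow. They are proved in Sections \ref{sec3}, \ref{sec4} and \ref{sec5}, respectively.

\section{Function spaces and preliminary estimates}\label{sec2}

\subsection{Notation}
Put $A=D_x^{1/2}$, $\omega=|\xi|^{1/2}$ and $f(u)=|u|^2u$. After the change $t\mapsto-t$, equation \eqref{MMT} becomes
\begin{equation}\label{eq}
\cE(u):=i\partial_tu-Au+f(u)=0.
\end{equation}
By the algebra property, it is locally well-posed in $H^s$ for $s>\frac12$, with persistence of regularity. We work with even functions of $x$, and linear means real-linear. The operator $f'(u)h=2|u|^2h+u^2\bar h$ is symmetric for $\ip{u,v}=\re\int u\bar v\,dx$. On $\R$, with $\widehat u=\int e^{-ix\xi}u\,dx$, we have
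\begin{equation}\label{planch}
\ip{u,v}=\frac2\pi\re\int_0^\infty\widehat u\,\overline{\widehat v}\,\omega\,d\omega.
\end{equation}
Let $\cH=\dot H^{1/4}(\R)$. We use the embeddings $\cH\subset L^4$ and $L^{4/3}\subset\cH^*$, and Hardy's inequality $\int|x|^{-1/2}|v|^2\les\|v\|_\cH^2$.

To pass from $\R$ to $\M$, set $\cJ h=A(\chi h)-\chi Ah$. Here $h$ is a function on $\R$, the first $A$ acts on $\M$, and the second acts on $\R$.

\begin{lemma}\label{lemJ}
The operator $\cJ$ is bounded from $H^s(\R)$ to $H^{s+1/2}(\M)$ for all $s\in\R$, and from $L^4(\R)$ to $H^{1/2}(\M)$. Moreover,
\begin{equation}\label{Jloc}
\|\cJ h\|_{H^{3/4}}\les\|h\|_{H^{-1}}+\|x^2h\|_{H^{3/4}}.
\end{equation}
The adjoint $\cJ^*w=\chi Aw-A(\chi w)$ is bounded from $L^2(\M)$ to $H^{1/2}(\R)$, and $[A,\chi]$ is bounded on $L^2(\M)$.
\end{lemma}

\begin{proof}
Since $\big||\xi|^{1/2}-|\xi'|^{1/2}\big|\les\ip{\xi-\xi'}\ip\xi^{-1/2}$, the commutator $[A,\chi]$ gains half a derivative, on $\R$ and on $\T$. The function $\cJ h$ is the commutator on $\R$ applied to $h$, periodised if $\M=\T$. Off the diagonal, $A$ has kernel $c|x-y|^{-3/2}$. So for $|x|\ge3$, the function $[A,\chi]h$ and its derivatives are $O(|x|^{-3/2}\|\chi h\|_{H^{-N}})$ for every $N$, and periodisation is harmless.

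The kernel also shows that $\cJ$ is smoothing on $L^4$ functions supported in $\{|x|\ge3\}$, and on distributions supported in $[-\frac12,\frac12]$. Splitting $h$ gives the $L^4$ bound and \eqref{Jloc}. The bound for $\cJ^*$ follows by duality.
\end{proof}

\subsection{The linearised operator}
This subsection takes place on $\R$. For $\sigma\in\C$, let
\[
W=W_1,\qquad V=V_\zeta=f'(W_\zeta),\qquad L=L_\zeta=A-V_\zeta,\qquad Z[\sigma]=Z_\zeta[\sigma]=\frac d{dr}W_{\zeta+r\sigma}\Big|_{r=0}.
\]
Differentiating $AW_\zeta=f(W_\zeta)$ gives $LZ[\sigma]=0$. Let $\partial_\zeta$ denote a real derivative in $\zeta\in\R^2$. Then $|\partial_\zeta^kW_\zeta|\les|\zeta|^{-k}|W_\zeta|$. The leading term $c_0\zeta|x|^{-1/2}$ of $W_\zeta$ at infinity is complex-linear in $\zeta$. Hence, with $y=x/|\zeta|^4$, $|\sigma|\le1$ and $k\ge2$,
\begin{equation}\label{decay}
\begin{gathered}
|AZ[\sigma]|\les|\zeta|^{-4}\ip y^{-3/2},\qquad |\partial_\zeta^kW_\zeta|\les|\zeta|^{-1-k}\ip y^{-5/2},\\
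|iZ[\sigma]-Z[i\sigma]|\les|\zeta|^{-2}\ip y^{-5/2}.
\end{gathered}
\end{equation}
These bounds are stable under $\partial_y$ and $|\zeta|\partial_\zeta$.

Put $K_0=\int W^3$, $\gamma=2K_0^2/\pi$ and $K_\zeta^\sigma=\widehat{AZ_\zeta[\sigma]}$. We have $\widehat{AW_\zeta}(\xi)=\zeta\,\widehat{W^3}(|\zeta|^4\xi)$, and $W^3$ is a symbol of order $-\frac32$. So each $(\xi\partial_\xi)^j\widehat{W^3}$ decays rapidly and is H\"older continuous of order $\frac12$. For all $j,k,N\ge0$ it follows that
\begin{equation}\label{Khat}
\begin{aligned}
\big|\partial_\zeta^k(\xi\partial_\xi)^j\widehat{AW_\zeta}\big|&\les|\zeta|^{1-k}\ip{|\zeta|^2\omega}^{-N},\\
\big|\partial_\zeta^k(\xi\partial_\xi)^j(\widehat{AW_\zeta}-K_0\zeta)\big|&\les|\zeta|^{1-k}\min(1,|\zeta|^2\omega).
\end{aligned}
\end{equation}
In particular, $\int AZ[\sigma]\,dx=K_0\sigma$.

We quote one spectral fact, obtained by stereographic projection; see \cite{Li,CFW}. With $x=\tan(\vartheta/2)$, the functions $\varphi_k=W\cos k\vartheta$, $k\ge0$, form an orthogonal basis of the even real functions in $\cH$, and
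\[
A\varphi_k=\mu_kW^2\varphi_k,\qquad \mu_k=\frac{\Gamma(k+\frac34)\Gamma(\frac14)}{\Gamma(k+\frac14)\Gamma(\frac34)}=1,\ 3,\ \tfrac{21}5,\ \dots
\]
At $\zeta=1$, the operator $L$ acts as $L_+=A-3W^2$ on real parts and as $L_-=A-W^2$ on imaginary parts. So its quadratic form has exactly one negative direction, its kernel is $\{Z[\sigma]:\sigma\in\C\}$, and it is invertible modulo this kernel. The next lemma adapts an argument from \cite{DM}.

\begin{lemma}\label{spec}
There are $\lambda_0>0$ and $Y_\pm\in H^\infty\cap\cH^*$ such that $xY_\pm'\in L^2$, $L_1Y_\pm=\pm i\lambda_0Y_\pm$ and $\ip{iY_+,Y_-}\ne0$. Set
\[
Y_{\pm,\zeta}=\zeta|\zeta|^{-4}Y_\pm(x/|\zeta|^4),\qquad p_\pm(w)=\ip{iw,Y_{\mp,\zeta}},\qquad D(w)=\min_{\sigma\in\C}\|w-Z_\zeta[\sigma]\|_\cH.
\]
Then, uniformly in $\zeta$ and $w\in\cH$,
\begin{equation}\label{coer}
\ip{L_\zeta w,w}\ge cD(w)^2-C\big(p_+(w)^2+p_-(w)^2\big).
\end{equation}
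\end{lemma}

\begin{proof}
By scaling and phase invariance, take $\zeta=1$. On $L^2$, the operator $L_-$ is nonnegative. It is injective, because $W\notin L^2$. Thus $B=L_-^{1/2}$ maps $H^{1/2}$ onto a dense subspace of $H^{1/4}$. Since $\ip{L_+W,W}<0$, the form
\[
\ip{L_+B\phi,B\phi}=\|L_-\phi\|_{L^2}^2-2\|WB\phi\|_{L^2}^2,\qquad\phi\in H^{1/2},
\]
takes negative values. As $WB:H^{1/2}\to L^2$ is compact, the form has an eigenvalue $-\lambda_0^2<0$, with a real eigenfunction $\phi$. Put
\[
Y_1=B\phi=2L_-(L_-^2+\lambda_0^2)^{-1}W^2Y_1,\qquad Y_2=2\lambda_0(L_-^2+\lambda_0^2)^{-1}W^2Y_1.
\]
Then $L_-Y_2=\lambda_0Y_1$ and $L_+Y_1=-\lambda_0Y_2$. So $Y_\pm=Y_1\pm iY_2$ satisfy the eigenvalue equations, which also give $Y_\pm\in\cH^*$. The identity $Y_\pm=(A\mp i\lambda_0)^{-1}VY_\pm$ gives $Y_\pm\in H^\infty$. It then gives $xY_\pm'\in L^2$, since $x(VY_\pm)'\in L^2$.

We have $\ip{LY_\pm,Y_\pm}=0$ and $\lambda_0\ip{iY_+,Y_-}=\ip{LY_+,Y_-}=-2\ip{L_-Y_2,Y_2}<0$. So the form of $L$ has signature $(1,1)$ on the span of $Y_\pm$. It is therefore nonnegative on the $L$-orthogonal complement $\{p_+=p_-=0\}$, where it vanishes only on $\ker L$. Since $V:\cH\to\cH^*$ is compact, \eqref{coer} follows by a weak compactness argument.
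\end{proof}

\subsection{Three propositions}
Statements about functions of $t>0$ refer to a sufficiently small interval $(0,t_*]$. Given $z^*\in H^\infty(\M)$, let $z$ solve \eqref{eq} with $z(0)=z^*$, and put
\[
g(t)=z(t,0).
\]
We call $z^*$ \emph{admissible} if there is a smooth function $\eps(t)>0$ with the following properties as $t\downarrow0$. With $\nu=\eps'/\eps$ and $\ell=\log(1/\eps)$, and for all $k\ge0$,
\begin{gather}
t\nu\to\infty,\qquad t\nu\les\log(1/t),\qquad|\nu^{(k)}|\les_kt^{-k}\nu,\label{adm1}\\
|g|=(1+o(1))\,\eps\nu\ell,\qquad g'=(1+o(1))\,\nu g,\qquad|g^{(k)}|\les_k\nu^k|g|.\label{adm2}
\end{gather}

\begin{proposition}\label{P1}
The even functions $z^*$ for which both $z^*$ and $\overline{z^*}$ are admissible are dense in the even subspace of $H^{1/2}(\M)$.
\end{proposition}

Fix an admissible $z^*$. By \eqref{adm1}, $\eps$ vanishes to infinite order at $0$, and $t^{-1},\nu,\ell\les_r\eps^{-r}$ for every $r>0$. Also $\nu'=o(\nu^2)$. Hence, for $p>0$, the function $\nu^k\eps^p$ increases near $0$, and $\int_0^t\nu^{k+1}\eps^p\les\nu^k\eps^p$. We call a path $\zeta(t)$ \emph{regular} if
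\[
|\zeta|\sim\eps\qquad\text{and}\qquad|\zeta^{(k)}|\les_k\nu^k\eps\quad\text{for all }k.
\]

Let $X$ be one of the spaces $H^s$, $\cH$, $L^\infty$. A smooth function $h(t,x)$ is \emph{tame} in $X$ if there is one $p_0\in\R$ such that
\[
\|\partial_t^k\partial_x^jh\|_X\les_{j,k}\eps^{p_0-4j}\qquad\text{for all }j,k.
\]
We write $h\in\cO^p(X)$ if $h$ is tame and $\|h\|_X\les\eps^{p-}$. The last notation means $\|h\|_X\les_r\eps^r$ for every $r<p$. For functions of $t$ alone we write $\cO^p$.

By the Landau--Kolmogorov inequalities, used in $x$ and on time intervals of length $\nu^{-1}$, the operators $\partial_t$ and $\eps^4\partial_x$ preserve $\cO^p(X)$. Interpolation also gives
\[
\cO^{p+2}(L^2)\subset\cO^p(H^{1/2})\subset\cO^p(L^\infty).
\]
Tameness in $L^2$ is preserved by $A$, by $\cJ$, and by multiplication by functions tame in $L^\infty$. So, to place an expression built from tame functions in $\cO^p$, we need only estimate its size.

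\begin{proposition}\label{P2}
There are a regular path $\zeta$ and a function $q\in\cO^1(H^{1/2}(\M))$ with
\begin{equation}\label{sharp}
\|\partial_t^kq\|_{L^\infty}\les\nu^{k+1}\eps\ell,\qquad k=0,1,
\end{equation}
such that $U=z+\chi W_\zeta+q$ satisfies $\cE(U)\in\cO^p(L^2)$ for every $p$.
\end{proposition}

Let $(0,T_0]$ be an interval on which $U$ is defined. For $0<t_1<t_2\le T_0$, consider
\begin{equation}\label{lin}
i\partial_tw=(A-f'(U))w+F\quad\text{on }[t_1,t_2]\times\M,\qquad w(t_1)\in\R\,\chi Y_{+,\zeta(t_1)}.
\end{equation}
We assume $w,F\in C_tH^{5/4}$, and write $p_\pm(t)$ for $p_\pm(\chi w(t))$ computed at $\zeta(t)$.

\begin{proposition}\label{P3}
There is $m_0$ with the following property. For each $m\ge m_0$ there is $T_m>0$ such that, if $t_2\le T_m$, solutions of \eqref{lin} satisfy
\begin{equation}\label{lin1}
\sup_{[t_1,t_2]}\eps^{-m}\|w\|_{L^2}\les_m\eps(t_2)^{-m}|p_+(t_2)|+\sup_{[t_1,t_2]}\eps^{-m}\|F\|_{H^{1/4}}.
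\end{equation}
For each integer $k\ge1$ there is $n_k>0$ such that, for any $t_2\le T_0$ and $t\in[t_1,t_2]$,
\begin{equation}\label{lin2}
\|w(t)\|_{H^{k+1/4}}\les_k\sup_{[t_1,t]}\eps^{-n_k}\|w\|_{L^2}+\int_{t_1}^t\eps^{-n_k}\|F\|_{H^{k+1/4}}\,dt'.
\end{equation}
The constants do not depend on $t_1$ or $t_2$.
\end{proposition}

Assuming these propositions, we prove the main results.

\begin{proof}[Proof of Theorem \ref{main}]
Take $u^*=z^*$ from Proposition \ref{P1}. The function $U+w$ solves \eqref{eq} exactly when $w$ solves the equation in \eqref{lin} with
\[
F=F(w)=-\cE(U)-f'(w)U-f(w).
\]
For $s\ge\frac54$ we have $\|U\|_{H^s}\les\eps^{-4s}$. So, if $\|w\|_{H^{5/4}}\le1$, then
\begin{equation}\label{nl}
\|F(w)\|_{H^s}\les_{s,N}\eps^N+\eps^{-4s}\|w\|_{H^{5/4}}\|w\|_{H^s}\qquad\text{for all }N.
\end{equation}
The corresponding bound holds for differences in $H^{5/4}$.

Fix $m\ge\max(m_0,n_1+6)$, a small $T\le T_{m+n_1}$, and any $t_1\in(0,T)$. For given $F$, the number $p_+(T)$ is an affine function of the real parameter in $w(t_1)$. By \eqref{lin1} with $F=0$, this function is injective. So \eqref{lin} has a unique solution on $[t_1,T]$ with $p_+(T)=0$. By \eqref{lin1} and \eqref{lin2}, it satisfies
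\[
\sup\eps^{-m}\|w\|_{H^{5/4}}\les\sup\eps^{-m-n_1}\|F\|_{H^{5/4}}.
\]
If $T$ is small, independently of $t_1$, the contraction principle now gives a solution of the nonlinear problem with $\|w\|_{H^{5/4}}\le\eps^m$ on $[t_1,T]$. It lies in $C_tH^\infty$, because $w(t_1)\in H^\infty$.

Suppose that $\|w\|_{H^{5/4}}\les\eps^r$ for some $r\ge m$, uniformly in $t_1$. Then $\|F(w)\|_{H^{5/4}}\les\eps^{r'}$ with $r'=r+1+n_1$. Apply Proposition \ref{P3} with exponent $r'$ and $t_2=\min(T,T_{r'})$. This gives $\|w\|_{H^{5/4}}\les\eps^{r+1}$ for $t\le t_2$. For $t\ge t_2$ the same bound is trivial. So it holds for every $r$. Now \eqref{lin2}, \eqref{nl} and Gronwall's lemma give
\[
\|w(t)\|_{H^s}\les_{s,N}\eps(t)^N\qquad\text{for all }s,N,
\]
uniformly in $t_1$. Let $t_1\to0$. A subsequence converges locally uniformly with all derivatives. The limit gives a solution $u=U+w\in C^\infty((0,T];H^\infty)$, with the same bounds on $w$. It satisfies \eqref{conv} as $t\downarrow0$. For $t<0$, apply this construction to $\overline{z^*}$ and use the symmetry $u(t)\mapsto\overline{u(-t)}$.

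Finally, $\chi W_\zeta\to0$ strongly in $L^2$ and weakly in $H^{1/4}$ as $\zeta\to0$. Moreover
\[
\ip{A(\chi W_\zeta),\chi W_\zeta}=\int\chi^2|W_\zeta|^4+\ip{\cJ W_\zeta,\chi W_\zeta}\to\pi c_0^4,\qquad\int|\chi W_\zeta|^4\to\pi c_0^4.
\]
The identities for the mass and the energy follow from \eqref{conv} and the conservation laws.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s<\frac14$ we have $u(t)\to u^*$ in $H^s$. Taking $u(t)$ as the datum, with $t<0$ close to $0$, proves (i). For (ii), the first solution is $u$, with $u(0)=u^*$. The second equals $u$ for $t<0$, and equals the smooth solution with datum $u^*$ for $t\ge0$. Both are continuous in $L^2$ and bounded in $H^{1/4}\subset L^4$, so both solve \eqref{MMT} across $t=0$.
\end{proof}

\section{Construction of the radiation}\label{sec3}

We raise the order of vanishing of $g$ by one unit at a time, using wave packets of very high frequency.

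\begin{proof}[Proof of Proposition \ref{P1}]
\step1 \emph{A double zero.}
No nontrivial combination of the functionals $\varphi(0)$ and $A\varphi(0)$ is continuous on $H^{1/2}$. So the even $\varphi\in H^\infty$ with $\varphi(0)=A\varphi(0)=0$ form a dense subspace. For such a datum,
\[
g(0)=g'(0)=0,\qquad g''(0)=-A^2\varphi(0)+Af(\varphi)(0).
\]
The last expression is a nonzero polynomial on this subspace, so it is nonzero on a dense subset. Fix $z_2^*$ in that subset. Choose $t_0>0$ so that all solutions with data within distance $1$ of $z_2^*$ in $H^1$ exist on $[-t_0,t_0]$. Decreasing $t_0$, the trace $g_2$ of the solution $z_2$ with datum $z_2^*$ is $t^2h_2(t)$, with $h_2$ smooth and nowhere zero on $[-t_0,t_0]$.

\step2 \emph{One more zero.}
Take $0\le\varrho\in C_c^\infty((0,\infty))$ with integral $1$, and set
\[
\psi(s)=\int e^{-is\omega}\varrho(\omega)\,d\omega,\qquad\theta=1-\psi,\qquad\phi_j(x)=(-i)^j\int\cos(\omega^2x)\varrho^{(j)}(\omega)\,d\omega.
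\]
Then $\psi$ is a Schwartz function, and the only real zero of $\theta$ is a simple zero at $0$. Also $\widehat{\phi_j}\in C_c^\infty(\R\setminus\{0\})$ and $(e^{-isA}\phi_j)(0)=s^j\psi(s)$.

Suppose that $z_n$ has trace $g_n=t^nh_n$, with $n\ge2$ and $h_n$ smooth and nowhere zero on $[-t_0,t_0]$. For small $\tau>0$ and $d\in\C^{n+1}$ with $|d|\le1$, let $z_{n+1}$ have the datum
\[
z_{n+1}^*=z_n^*+\tau^n\Big(-h_n(0)\phi_n+\sum_{j=0}^nd_j\phi_j\Big)(x/\tau^2).
\]
On $\T$ we periodise the added term. Its $H^{n/2}$ norm is $O(\tau)$. Constants in this step depend on $z_n$, but not on $\tau$ or $d$.

Write $z_{n+1}-z_n=\tau^nv(t/\tau,x/\tau^2)$ and $\tilde z(s,y)=z_n(\tau s,\tau^2y)$. Then
\[
i\partial_sv-Av=-\tau\big(f'(\tilde z)v+\tau^nf'(v)\tilde z+\tau^{2n}f(v)\big).
\]
All derivatives of $\tilde z$ are bounded. By Gronwall's lemma, all Sobolev norms of $v$ are bounded for $|s|\le t_0/\tau$. Hence all derivatives of $v-e^{-isA}v(0)$ are $O(\tau\ip s)$. On $\T$, non-stationary phase shows that periodisation changes the free trace and its derivatives by $O(\tau)$ on this interval. Therefore
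\[
\tau^{-n}g_{n+1}(\tau s)=s^nh_n(\tau s)\theta(s)+\Xi(s),\qquad\Xi(s)=\psi(s)\sum_{j=0}^nd_js^j+r_d(s).
\]
Here $|\partial_s^kr_d|\les_k\tau\ip s$, and these derivatives depend continuously on $d$.

Since $\psi(0)=1$, the map from $d$ to the $n$-jet of $\psi\sum d_js^j$ at $0$ is invertible. Brouwer's theorem gives $d=O(\tau)$ such that $\Xi=O(s^{n+1})$ at $0$. For this $d$,
\[
g_{n+1}(t)=g_n(t)\,\theta(t/\tau)\,(1+e_n(t)),\qquad e_n(\tau s)=\frac{\Xi(s)}{s^nh_n(\tau s)\theta(s)}.
\]
The function $e_n$ is smooth on $[-t_0,t_0]$, and $|(t\partial_t)^ke_n|\les\tau$ for $k\le n-1$. This follows from Taylor's formula for $|s|\le1$, and from the bounds on $r_d$ for $|s|\ge1$.

Given $\delta\in(0,1)$, choose $\tau=\tau_n$ so small that $\tau_n\le\tau_{n-1}/2$ (with $\tau_1=1$), and
\[
\|z_{n+1}^*-z_n^*\|_{H^{n/2}}\le2^{-n}\delta,\qquad|(t\partial_t)^k\log(1+e_n)|\le2^{-n}\quad(k\le n-1).
\]
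Then $z_{n+1}$ satisfies the induction hypothesis.

\step3 \emph{The limit.}
The data $z_n^*$ converge in $H^\infty$ to some $z^*$ with $\|z^*-z_2^*\|_{H^1}\le\delta$. Its trace is $g=g_2\prod_{n\ge2}\theta(t/\tau_n)(1+e_n)$, which does not vanish for $0<|t|\le t_0$.

Let $\Theta=s\theta'/\theta$. The functions $\Theta-\mathbf 1_{|s|\le1}$ and $(s\partial_s)^k\Theta$, $k\ge1$, are $O(\min(|s|,|s|^{-1}))$. As $(\tau_n)$ is lacunary, $\mu=tg'/g$ satisfies
\[
\mu(t)=\#\{n:\tau_n\ge|t|\}+O(1),\qquad(t\partial_t)^k\mu=O_k(1)\quad(k\ge1).
\]
For $t>0$ put $\mu_r=\re\mu$ and $\Lambda=\log(1/|g|)$. Then $t\Lambda'=-\mu_r$, $\mu_r\to\infty$ and $\mu_r\les\log(1/t)=o(\Lambda)$. Define $\eps=t|g|/(\mu_r\Lambda)$. We find
\[
t\nu=\mu_r+1-\frac{t\mu_r'}{\mu_r}+\frac{\mu_r}\Lambda,\qquad\ell=(1+o(1))\Lambda.
\]
Thus $t\nu=\mu+O(1)$ and $(t\partial_t)^k(t\nu)=O_k(1)$ for $k\ge1$. This gives \eqref{adm1} and \eqref{adm2}. The trace associated with $\overline{z^*}$ is $\overline{g(-t)}$, and the same argument applies to it.
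\end{proof}

\section{The approximate solution}\label{sec4}

In this section we prove Proposition \ref{P2}. Let $\cD=i\partial_t-A+f'(z)$ on $\M$. Expanding the cubic term for $U=z+\chi W_\zeta+q$, we obtain
\begin{equation}\label{err}
\cE(U)=\cD(\chi W_\zeta+q)+\chi AW_\zeta+\chi V_\zeta(g+\chi q)+\cR(\zeta,q),
\end{equation}
where
\[
\cR=(\chi^3-\chi)f(W_\zeta)+\chi V_\zeta(\chi z-g)+f'(q)(\chi W_\zeta+z)+f''(\chi W_\zeta)[q,z]+f(q).
\]
Let $\zeta$ be regular and $q\in\cO^1(H^{1/2})$. We have $|V_\zeta|\les\eps^2/|x|$, $|\chi z-g|\les|x|$ and $\|\chi W_\zeta\|_{L^2}\les\eps\ell^{1/2}$. Hence, if $p>1$, $a\in\cO^p$ and $r\in\cO^p(H^{1/2})$, then
\begin{equation}\label{rem}
\cR(\zeta,q)\in\cO^2(L^2),\qquad\cR(\zeta+a,q+r)-\cR(\zeta,q)\in\cO^{p+1}(L^2).
\end{equation}

\subsection{The outer problem}
Let $\cG F$ be the solution of $\cD h=F$ with $h(0)=0$. Gronwall's lemma gives $\|\cG F(t)\|_{H^s}\les\int_0^t\|F\|_{H^s}$. If $F$ is a smooth $H^s$-valued function that vanishes to infinite order at $t=0$, then so is $\cG F$, and
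\begin{equation}\label{dG}
\partial_t\cG F=\cG\big(\partial_tF-(\partial_tf'(z))\,\cG F\big).
\end{equation}
This follows by differentiating Duhamel's formula, written as a convolution in time.

\begin{lemma}\label{outer}
For $p>0$, the operator $\cG$ maps $\cO^p(L^2)$ to $\cO^p(H^{1/2})$.
\end{lemma}

\begin{proof}
Let $h=\cG F$. By \eqref{dG}, $\|\partial_t^kh\|_{L^2}\les\eps^{p-}$ for all $k$. The equation $Ah=i\partial_th+f'(z)h-F$ then gives $\|\partial_t^kh\|_{H^{(n+1)/2}}\les\eps^{p-2n-}$, by induction on $n\ge0$.
\end{proof}

Next we study the waves emitted by the bubble. Let $K(t,\xi)$ vanish at $t=0$, and define $\Phi[K]$ on $\R$ by
\[
\widehat{\Phi[K]}=i\int_0^te^{-i(t-s)\omega}K(s)\,ds=\int_0^t\frac{1-e^{-i(t-s)\omega}}\omega\,\partial_sK(s)\,ds.
\]
Then $(i\partial_t-\omega)\widehat\Phi=-K$. Put $\cT=\cJ-\chi(f'(z)-f'(g))$. Since $z$ is even, $f'(z)-f'(g)$ is $x^2$ times a smooth function. So $\cT$ and its time derivatives are bounded on $H^{3/4}$ and satisfy \eqref{Jloc}. Use the first bound for the low frequencies of $\Phi$, and the second for the high frequencies. For $|\xi|\gtrsim1$, each $\xi$-derivative of the last integrand gains at least $|\xi|^{-1/2}$. This gives
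\begin{equation}\label{TPhi}
\|\cT\Phi[K](t)\|_{H^{3/4}}\les\sum_{j\le2}\int_0^t\big\|\ip\xi^{-3/4}(\xi\partial_\xi)^j\partial_sK\big\|_{L^2_\xi}\,ds,
\end{equation}
and the same bound for $\partial_t^k\cT$ in place of $\cT$.

In particular, for a function $a(t)$ with $a(0)=0$ we may define
\[
\cS a(t)=K_0\,\big(\cG\cT\Phi[K_0a]\big)(t,0).
\]
By \eqref{TPhi} and \eqref{dG},
\begin{equation}\label{S}
|\cS a|\les\int_0^t|a'|,\qquad\big|\partial_t^k\cS a-\cS a^{(k)}\big|\les_k\sum_{j=1}^k\int_0^t|a^{(j)}|,
\end{equation}
where the second bound is for smooth $a$ vanishing to infinite order at $0$.

By \eqref{Khat}, the formula
\[
\re\big(\bar\sigma\,\cC(\zeta)a\big)=\frac2\pi\re\, i\int_0^\infty\big(K_\zeta^a\overline{K_\zeta^\sigma}-K_0^2a\bar\sigma e^{-\omega}\big)\frac{d\omega}\omega\qquad(a,\sigma\in\C)
\]
defines a smooth map $\cC$ from $\C\setminus\{0\}$ to the real $2\times2$ matrices. With $\eta=\eps^{1/2}$, define the \emph{modulation operator} by
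\[
\cM_\zeta a=i\gamma\Big(\frac32\ell a'+\cK a'\Big)+\cC(\zeta/\eps)a'+\cS a,\qquad\cK\phi(t)=\int_0^t\frac{\phi(t-\tau)}{\tau-i\eta(t)}\,d\tau.
\]

\begin{lemma}\label{match}
Let $\zeta$ be regular, and assume one of the following:
\begin{itemize}
\item[(i)] $S=W_\zeta$, $a=\zeta$ and $p=1$;
\item[(ii)] $S=Z_\zeta[a]$, where $a\in\cO^p$ and $p>1$.
\end{itemize}
Then there is $R\in\cO^p(H^{1/2})$ such that $\cD(\chi S+R)=-\chi AS$ and, for each $\sigma\in\C$,
\begin{equation}\label{matcheq}
\ip{\chi R,AZ[\sigma]}-\re\big(\bar\sigma(\cM_\zeta a+\cB a)\big)\in\cO^{p+1/2}.
\end{equation}
In case {\rm(i)}, $\cB=0$ and $R$ satisfies \eqref{sharp}. In case {\rm(ii)}, $\cB(t)=O(\nu)$ is a tame real $2\times2$ matrix independent of $a$.
\end{lemma}

\begin{proof}
Let $K=\widehat{AS}$. By \eqref{Khat},
\begin{equation}\label{Kb}
|\partial_t^k(\xi\partial_\xi)^jK|\les\eps^{p-}\ip{\eps^2\omega}^{-N},\qquad|\partial_t^k(\xi\partial_\xi)^j(K-K_0a)|\les\eps^{p-}\min(1,\eps^2\omega).
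\end{equation}
In case (i), $\eps^{p-}$ can be replaced by $\nu^k\eps$. Set $\Phi=\Phi[K]$, $R_0=\Phi-S$, and
\[
R=\chi R_0+\cG\cT\Phi-\cG(\chi f'(g)\Phi).
\]
Since $\cD(\chi\Phi)=-\chi AS-\cJ\Phi+\chi f'(z)\Phi$, the function $R$ solves the stated equation.

\step1 \emph{Size of $R$.}
We have
\begin{equation}\label{R0}
\widehat{R_0}=-\frac1\omega\int_0^te^{-i(t-s)\omega}\partial_sK\,ds.
\end{equation}
Time derivatives pass to $K$. Repeated integration by parts for $\omega\ge1$ gives
\[
|\partial_t^k\widehat\Phi|+\omega|\partial_t^k\widehat{R_0}|\les\eps^{p-}\ip\omega^{-1}\ip{\eps^2\omega}^{-N}.
\]
So $\Phi\in\cO^p(L^2)$, $R_0\in\cO^p(L^\infty)$ and $\chi R_0\in\cO^p(H^{1/2})$. By Lemma \ref{outer}, $R\in\cO^p(H^{1/2})$, and its last term is in $\cO^{p+2}(H^{1/2})$.

In case (i), integrating by parts only for $\omega\ge\nu$ gives
\[
\omega|\partial_t^k\widehat{R_0}|\les\nu^k\eps\,\ip{\omega/\nu}^{-1}\ip{\eps^2\omega}^{-N},
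\]
and hence $\|\partial_t^kR_0\|_{L^\infty}\les\nu^{k+1}\eps\ell$. Also $\|\partial_t^k\cG\cT\Phi\|_{H^{3/4}}\les\nu^k\eps$, by \eqref{TPhi} and \eqref{dG}. This proves \eqref{sharp} for $R$.

\step2 \emph{The term $\cG\cT\Phi$.}
All terms in \eqref{matcheq} are tame; for $\cK$ see \eqref{cKb} below. So we need only estimate sizes. By \eqref{TPhi} and \eqref{Kb}, replacing $K$ by $K_0a$ changes $\cG\cT\Phi$ by $O(\eps^{p+1-})$ in $H^{3/4}$. Now $H^{3/4}\subset C^{1/4}$, and by \eqref{decay}
\[
\int AZ[\sigma]=K_0\sigma,\qquad\int|AZ[\sigma]|\les1,\qquad\int|x|^{1/4}|AZ[\sigma]|\les\eps.
\]
It follows that
\[
\ip{\chi R,AZ[\sigma]}=\ip{R_0,AZ[\sigma]}+\re(\bar\sigma\cS a)+O(\eps^{p+1-}).
\]

\step3 \emph{The term $R_0$.}
By \eqref{planch} and \eqref{R0},
\[
\ip{R_0,AZ[\sigma]}=-\frac2\pi\re\int_0^\infty\int_0^te^{-i(t-s)\omega}\partial_sK\,ds\ \overline{K^\sigma_{\zeta(t)}}\,d\omega.
\]
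Insert $1=e^{-\eta\omega}+(1-e^{-\eta\omega})$, with $\eta=\eta(t)$. In the first part, replace $\partial_sK$ by $K_0a'(s)$ and $K_\zeta^\sigma$ by $K_0\sigma$. The error is $O(\eps^{p+2-}\eta^{-2})$, and the result is $\re(i\gamma\bar\sigma\cK a')$.

In the second part, integration by parts shows that the inner integral is
\[
\frac{\partial_tK}{i\omega}+O\big(\eps^{p-}\omega^{-1}\ip\omega^{-1}\big).
\]
The remainder contributes $O(\eps^{p-}\eta)$. The main term is $\frac2\pi\re\,iI$, where
\begin{align*}
I&=\int_0^\infty(1-e^{-\eta\omega})\,\partial_tK\,\overline{K_\zeta^\sigma}\,\frac{d\omega}\omega\\
&=K_0^2a'\bar\sigma\log\Big(1+\frac\eta{\eps^2}\Big)+\int_0^\infty\big(\partial_tK\,\overline{K_\zeta^\sigma}-K_0^2a'\bar\sigma e^{-\eps^2\omega}\big)\frac{d\omega}\omega+O(\eps^{p+2-}\eta^{-1}).
\end{align*}
Here we used Frullani's integral and \eqref{Kb}. The logarithm is $\frac32\ell+O(\eps^{3/2})$.

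In case (i), $\partial_tK=K_\zeta^{a'}$. Since $K_\zeta^\sigma(\xi)=K_{\zeta/\eps}^\sigma(\eps^4\xi)$, the last integral yields the term $\cC(\zeta/\eps)a'$. In case (ii), $\partial_tK$ also contains the derivative of $K_\zeta^a$ with respect to $\zeta$ in the direction $\zeta'$. By \eqref{Khat}, this is $O(\nu|a|\min(\eps^2\omega,(\eps^2\omega)^{-1}))$. Its contribution defines $\cB a$.
\end{proof}

\subsection{The inner problem}

\begin{lemma}\label{inner}
Let $\zeta$ be regular, and let $H=|W_\zeta|^2\rho$ with $\rho\in\cO^p(L^\infty(\R))$. Assume that $\ip{H,Z[\sigma]}\in\cO^{p+1/2}$ for each $\sigma\in\C$. Then there is $h\in\cO^p(H^{1/2}(\M))$ such that
\[
\cD h+\chi^2V_\zeta h+\chi H\in\cO^{p+1/2}(L^2).
\]
If $\rho$ satisfies \eqref{sharp}, then so does $h$.
\end{lemma}

\begin{proof}
At each time there is a unique pair $(v,c)\in\cH\times\C$ with
\begin{equation}\label{ell}
L_\zeta v+AZ[c]=H,\qquad\ip{v,AZ[\sigma]}=0\quad\text{for all }\sigma.
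\end{equation}
Pairing with $Z[\sigma]$ gives $\|AZ[c]\|_{L^2}\sim\eps^{-2}|c|\les\max_{|\sigma|=1}|\ip{H,Z[\sigma]}|$.

Consider \eqref{ell} first for $|\zeta|\sim1$. As $W^2\in L^{4/3}$, we have $\|v\|_\cH+|c|\les\|\rho\|_{L^\infty}$. Then $Av=Vv+H-AZ[c]$ is bounded in $L^{4/3}\cap L^4$. The kernel of $A^{-1}$ is a multiple of $|x|^{-1/2}\in L^{4/3}+L^4$, so $\|v\|_{L^\infty}\les\|\rho\|_{L^\infty}$. The same equation gains half a derivative at each use. It therefore bounds $Av$ in every $H^s$ by finitely many derivatives of $\rho$ in $L^\infty$. Derivatives of $(v,c)$ in $\zeta$ solve systems of the same type, with a bounded right-hand side in the constraint, and obey the same bounds.

Now freeze $\eps$ at a given time and rescale $x$ by $\eps^4$. We find that $v\in\cO^p(L^\infty)\cap\cO^{p+1}(\cH)$ and $Av\in\cO^p(L^2)$. We also get
\[
\|v\|_{L^\infty}\les\|\rho\|_{L^\infty},\qquad\|\partial_tv\|_{L^\infty}\les\nu\|\rho\|_{L^\infty}+\|\partial_t\rho\|_{L^\infty}.
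\]
Take $h=\chi v$. Then
\[
\cD h+\chi^2Vh+\chi H=\chi AZ[c]+(i\partial_t+f'(z))\chi v-\cJ v+(\chi^3-\chi)Vv.
\]
The last three terms are $O(\|v\|_{L^4}+\|\partial_tv\|_{L^4})=O(\eps^{p+1-})$ in $L^2$.
\end{proof}

\subsection{The modulation equation}

\begin{lemma}\label{volt}
{\rm(i)} There is a regular path $\zeta$ with $\cM_\zeta\zeta=-K_0g$.

{\rm(ii)} Let $\zeta$ be regular, let $\cB=O(\nu)$ be a tame matrix, and let $\psi\in\cO^p$ with $p>1$. Then $\cM_\zeta a+\cB a=\psi$ has a solution $a\in\cO^p$.
\end{lemma}

\begin{proof}
For small $t$ we have $\int_0^t|\tau-i\eta|^{-1}d\tau\le\log(1/\eta)=\ell/2$. For $j\ge1$, the function $\partial_t^j(\tau-i\eta)^{-1}$ is $O(\nu^j)$ in $L^1_\tau$. Thus
\begin{equation}\label{cKb}
|\cK\phi|\le\frac\ell2\sup_{(0,t]}|\phi|,\qquad\big|\partial_t^k\cK\phi-\cK\phi^{(k)}\big|\les_k\sum_{j<k}\nu^{k-j}\sup_{(0,t]}|\phi^{(j)}|,
\end{equation}
where the second bound is for smooth $\phi$ vanishing to infinite order at $0$.

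(i) Write $\zeta=\int_0^t\phi$. The equation becomes
\begin{equation}\label{fp}
\phi=\phi_0-\frac2{3\ell}\cK\phi+\frac{2i}{3\gamma\ell}\big(\cC(\zeta/\eps)\phi+\cS\zeta\big),\qquad\phi_0=\frac{2iK_0g}{3\gamma\ell}.
\end{equation}
By \eqref{adm2}, $|\phi_0|=(c+o(1))\eps'$ for a constant $c>0$, and $(\phi_0/\nu)'=(1+o(1))\phi_0$. Hence $|\int_0^t\phi_0|=(c+o(1))\eps$.

Consider the set of continuous $\phi$ with $|\phi-\phi_0|\le\frac34c\eps'$, with the norm $\sup|\phi|/\eps'$. On this set, $c/5\le|\zeta|/\eps\le2c$. Since $\eps'$ is increasing, \eqref{cKb} and \eqref{S} show that the right side of \eqref{fp} is within $(\frac7{12}+o(1))c\eps'$ of $\phi_0$. They also show that its Lipschitz constant is at most $\frac13+O(1/\ell)$. So on a short interval it is a contraction of this set.

Let $\phi_n$ be the Picard iterates starting from $\phi_0$. They are smooth and vanish to infinite order at $0$. Suppose that $|\phi_n^{(j)}|\les\nu^{j+1}\eps$ for $j<k$, uniformly in $n$. Differentiating \eqref{fp} and using \eqref{cKb} and \eqref{S}, we get
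\begin{equation}\label{iter}
|\phi_{n+1}^{(k)}(t)|\le\frac12\sup_{(0,t]}|\phi_n^{(k)}|+C_k\nu^{k+1}\eps.
\end{equation}
The interval does not depend on $k$, because the top-order terms have the same coefficients for every $k$. Hence $|\phi_n^{(k)}|\les_k\nu^{k+1}\eps$ uniformly in $n$, and $\zeta$ is regular.

(ii) Put $\phi=a'$ and rewrite the equation as in \eqref{fp}. Let $1\le r<p$. If $|\phi|\le\nu\eps^r$, then $|a|\le\eps^r$, and so $|\cB a|\les\nu\eps^r$. Thus the map is a contraction for the norm $\sup|\phi|/(\nu\eps^r)$, on an interval independent of $r$. The iterates starting from $0$ satisfy \eqref{iter} with $\eps^{p-}$ in place of $\nu^{k+1}\eps$. Hence $a\in\cO^p$.
\end{proof}

\subsection{Proof of Proposition \ref{P2}}
Let $p_n=1+\frac n2$. We construct $U_n=z+\chi W_{\zeta_n}+q_n$, with $\zeta_n$ regular, $q_n\in\cO^1(H^{1/2})$ and $\cE(U_n)\in\cO^{p_n}(L^2)$. The time interval may shrink with $n$.

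\step1 \emph{The first approximation.}
Take $\zeta_1$ from Lemma \ref{volt}(i) and $R$ from Lemma \ref{match}(i). Put $H=V(g+\chi R)$. Since $VZ=AZ$,
\[
\ip{H,Z[\sigma]}=K_0\re(\bar\sigma g)+\ip{\chi R,AZ[\sigma]}\in\cO^{3/2}.
\]
Let $h$ be given by Lemma \ref{inner}, and set $q_1=R+h$. Then $q_1$ satisfies \eqref{sharp}. By \eqref{err} and \eqref{rem}, $\cE(U_1)\in\cO^{3/2}(L^2)$.

\step2 \emph{A cancellation.}
Suppose that $U=U_n$ has been constructed, and write $\zeta,q,p$ for $\zeta_n,q_n,p_n$. Let $V'[a]$ be the derivative of $V_\zeta$ in the direction $a$. We claim that
\begin{equation}\label{canc}
\big|\ip{V'[a](g+\chi q),Z[\sigma]}\big|\les\nu\qquad\text{for }|a|,|\sigma|\le1.
\end{equation}
A direct estimate would lose a factor $\ell$.

Let $\Psi$ be the second derivative of $W_\zeta$ in the directions $a$ and $\sigma$. Then $L\Psi=V'[a]Z[\sigma]$ and $\int A\Psi=0$. By \eqref{decay}, $\|\Psi\|_{L^{4/3}}\les1$ and $\|\Psi\|_{L^2}\les\eps^{-1}$. The pairing in \eqref{canc} equals $\ip{A(\chi q)-V(g+\chi q),\Psi}$. Multiplying \eqref{err} by $\chi$, we find on $\R$ that
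\begin{align*}
A(\chi q)-V(g+\chi q)={}&\chi(i\partial_t+f'(z))(\chi W_\zeta+q)-\chi\cJ W_\zeta-\cJ^*q\\
&-(1-\chi^2)V(g+\chi q)+\chi\big(\cR-\cE(U)\big).
\end{align*}
The last term is $O(\eps)$ in $L^2$, and the others are $O(\nu)$ in $L^4$. This proves \eqref{canc}.

\step3 \emph{The next approximation.}
Put $r_0=-\cG\cE(U)\in\cO^p(H^{1/2})$. For $a\in\cO^p$, take $R$ from Lemma \ref{match}(ii), and set
\[
H=V\chi(r_0+R)+V'[a](g+\chi q).
\]
Then $H/|W_\zeta|^2\in\cO^p(L^\infty)$. By \eqref{matcheq} and \eqref{canc}, modulo $\cO^{p+1/2}$,
\[
\ip{H,Z[\sigma]}=\re\big(\bar\sigma(\cM_\zeta a+\widetilde\cB a-\psi)\big).
\]
Here $\widetilde\cB=O(\nu)$ is tame, $\psi\in\cO^p$ comes from $r_0$, and neither depends on $a$. Choose $a$ by Lemma \ref{volt}(ii), and then $h$ by Lemma \ref{inner}. Define
\[
\zeta_{n+1}=\zeta+a,\qquad q_{n+1}=q+r,\qquad r=r_0+R+h.
\]
The path $\zeta_{n+1}$ is regular, because $p>1$. By \eqref{decay}, $W^{(2)}=W_{\zeta+a}-W_\zeta-Z[a]$ belongs to $\cO^{2p-1}(L^2)$. From \eqref{err} we obtain
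\begin{align*}
\cE(U_{n+1})={}&\big(\cD h+\chi^2Vh+\chi H\big)+\big(\cR(\zeta+a,q+r)-\cR(\zeta,q)\big)\\
&+(i\partial_t+f'(z))\chi W^{(2)}-\cJ W^{(2)}\\
&+\chi\big(V_{\zeta+a}-V_\zeta-V'[a]\big)(g+\chi q)+\chi^2(V_{\zeta+a}-V_\zeta)r.
\end{align*}
The first line is in $\cO^{p+1/2}(L^2)$. The other two are in $\cO^{2p-1}(L^2)$, since $\|\partial_\zeta^kV\|_{L^2}\les\eps^{-k}$. As $p\ge\frac32$, we conclude that $\cE(U_{n+1})\in\cO^{p_{n+1}}(L^2)$.

\step4 \emph{Summation.}
We have $U_{n+1}-U_n\in\cO^{p_n}(L^2)$, and $|\partial_t^k\chi(t/\tau)|\les t^{-k}$ uniformly in $\tau$. So we can choose $\tau_n\downarrow0$ such that $d_n=\chi(t/\tau_n)(U_{n+1}-U_n)$ is defined for all $t>0$ and
\[
\|\partial_t^k\partial_x^jd_n\|_{L^2}\le2^{-n}\eps^{p_n-1/4-4j}\qquad\text{for }j+k\le n.
\]
Put $U=U_1+\sum_nd_n$. Then $U-U_n\in\cO^{p_n-1/4}(L^2)$, and hence $\cE(U)\in\cO^{p_n-9/4}(L^2)$, for every $n$. Finally take $\zeta=\zeta_5$ and $q=q_5+U-U_5$. Then $q-q_1\in\cO^{5/4}(H^{1/2})$, so $q$ inherits \eqref{sharp} from $q_1$. \qed

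\section{Estimates for the linearised flow}\label{sec5}

\subsection{The estimate at a fixed scale}
We first work on $\R$, in variables in which the bubble has unit size and changes at a small rate $b$. In this subsection $\ell=\log(1/b)$.

\begin{lemma}\label{block}
For each $C_1\ge1$ there are $\delta,b_0\in(0,1)$ and $C_2$ with the following property. Let $0<b\le b_0$, and let $I=[s_0,s_1]$ have length at most $\delta/b$. Let $\zeta(s)$ be a path and $P(s,x)$ a symmetric real $2\times2$ matrix such that, on $I$,
\begin{gather*}
C_1^{-1}\le|\zeta|\le C_1,\qquad|\zeta'|\le C_1b,\qquad|\zeta''|\le C_1b^2,\\
|P|+b^{-1}|\partial_sP|\le C_1b\big(1+\ell\ip x^{-1/2}\big).
\end{gather*}
Suppose that $w\in C^1(I;H^{1/2})$ and $F\in C(I;H^{1/4})$ satisfy $i\partial_sw=(L_\zeta-P)w+F$. Then $\cN=\|w\|_{L^2}+b^{-1/2}D(w)$ satisfies
\[
\sup_I\cN\le C_2\Big(\cN(s_0)+b^{-1/2}\sup_I(|p_+|+|p_-|)+\sup_I\big(b^{-1}\|F\|_{L^2}+b^{-3/2}\|F\|_\cH\big)\Big).
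\]
\end{lemma}

\begin{proof}
Implicit constants depend only on $C_1$. Write $w=Z[a]+v$, with $v$ orthogonal to $\ker L$ in $\cH$. Then $D=\|v\|_\cH$ and $Lw=Lv$. Put
\[
N=\sup_I\big(\cN+b^{-1}\|F\|_{L^2}+b^{-3/2}\|F\|_\cH\big).
\]

\step1 \emph{Size of $a$.}
For $2\le h\le1/b$, let $Z^h=hA(1+hA)^{-1}Z$. For $|\sigma|\le1$, \eqref{planch} and \eqref{Khat} give
\begin{gather*}
\|Z^h[\sigma]\|_\cH\les1,\qquad\|Z^h[\sigma]\|_{L^2}\les\ell^{1/2},\\
\|Z^h[\sigma]\|_{\cH^*}\les h^{1/2},\qquad\|Z[\sigma]-Z^h[\sigma]\|_\cH\les h^{-1/2}.
\end{gather*}
They also give
\begin{equation}\label{Om}
\Omega^h(a,\sigma):=\ip{iZ[a],Z^h[\sigma]}=\frac2\pi\re\int_0^\infty\frac{iK_\zeta^a\overline{K_\zeta^\sigma}}{\omega+h^{-1}}\,d\omega=\gamma\log h\,\re(ia\bar\sigma)+O(|a|).
\end{equation}
By \eqref{decay}, $\|\partial_sZ[\sigma]\|_{\cH^*}\les b$, so the coefficients of $\Omega^h$ have derivative $O(b)$. Moreover,
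\begin{equation}\label{mom}
\ip{iw,Z^h[\sigma]}=\Omega^h(a,\sigma)+O(h^{1/2}D).
\end{equation}
Taking $h=1/b$ and $\sigma=ia/|a|$, we obtain
\begin{equation}\label{asize}
\ell|a|\les\ell^{1/2}\|w\|_{L^2}+b^{-1/2}D,\qquad\text{and hence}\qquad\|w\|_\cH\les\ell^{-1/2}\cN.
\end{equation}

\step2 \emph{Time regularity of local averages.}
Suppose that $\|\Psi\|_\cH\les1$, $\|\Psi\|_{L^2}\les\ell^{1/2}$ and $\|\partial_s\Psi\|_{\cH^*}\les b$. The equation, Hardy's inequality and \eqref{asize} give
\begin{equation}\label{dc}
\frac d{ds}\ip{iw,\Psi}=\ip{Lv,\Psi}+O(b\ell^{1/2}N).
\end{equation}
If in addition $\|\Psi\|_{\cH^*}\les1$, we call $c=\ip{iw,\Psi}$ a \emph{local average}. Then $|c|\les\ell^{-1/2}N$ and $|c'|\les b^{1/2}N$. The functions $\re a$ and $\im a$ are local averages, because $a$ is determined by the pairings $\ip{w,AZ[\sigma]}$.

Let $h_0$ be a large constant. We claim that every local average satisfies
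\begin{equation}\label{holder}
|c(s+h)-c(s)|^2\les N^2bh\,\varpi(h),\qquad\varpi(h)=\begin{cases}h,&h\le h_0,\\ (1+bh\ell)(\log h)^{-2},&h>h_0.\end{cases}
\end{equation}
For $h\le h_0$, this follows from the bound on $c'$. For $h>h_0$, use \eqref{dc} with $\Psi=Z^h[\sigma]$. We have
\[
\ip{Lv,Z^h[\sigma]}=\ip{Lv,Z^h[\sigma]-Z[\sigma]}=O\big((b/h)^{1/2}N\big).
\]
Integrate over $[s,s+h]$, and use \eqref{mom} and then \eqref{Om}. The result is
\[
\log h\ |a(s+h)-a(s)|\les N\big((bh)^{1/2}+bh\ell^{1/2}\big).
\]
A general local average has the form $c=\ip{iZ[a],\Psi}+O(b^{1/2}N)$. Its increment is therefore bounded by a constant times $|a(s+h)-a(s)|+bh\ell^{-1/2}N+b^{1/2}N$. Since $\log h\le\ell$, this proves \eqref{holder}.

\step3 \emph{A Young integral.}
Let $J\subset I$ be an interval, and let $h_k=2^{-k}|J|$. Since $h_k\le1/b$, we have $\sum_k\varpi(h_k)\les1$. Indeed, the terms $h_k\le h_0$ and $(\log h_k)^{-2}$ are summable. For the terms $bh_k\ell(\log h_k)^{-2}$, split the sum at $h_k=b^{-1/2}$.

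Let $c_1,c_2$ be local averages. Let $\Sigma_k$ be the left Riemann sum of $\int_Jc_1\,dc_2$ for the partition into $2^k$ equal parts. Then $|\Sigma_0|\les N^2/\ell$. The difference $\Sigma_{k+1}-\Sigma_k$ is a sum of $2^k$ products of an increment of $c_1$ and an increment of $c_2$, over intervals of length $h_{k+1}$. By \eqref{holder}, it is $O(N^2b|J|\varpi(h_{k+1}))$. Summing in $k$, we get
\begin{equation}\label{young}
\Big|\int_Jc_1c_2'\,ds\Big|\les(\delta+\ell^{-1})N^2.
\end{equation}

\step4 \emph{Two quadratic forms.}
Let $G$ be one of the symmetric multiplication operators $iV-Vi$ and $b^{-1}\partial_sV$. We claim that
\begin{equation}\label{Gb}
\Big|\int_J\ip{Gw,w}\,ds\Big|\les(\delta+\ell^{-1})N^2.
\end{equation}
In both cases $|G|\les\ip x^{-1}$ and $GZ[\sigma]=L\Psi[\sigma]$, where
\[
\Psi[\sigma]=iZ[\sigma]-Z[i\sigma]\qquad\text{or}\qquad\Psi[\sigma]=b^{-1}\partial_sZ[\sigma],
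\]
respectively. By \eqref{decay}, $c_\sigma=\ip{iw,\Psi[\sigma]}$ is a local average. Also $\ip{GZ[a],Z[a]}=\ip{\Psi[a],LZ[a]}=0$. So Hardy's inequality, \eqref{dc} and \eqref{asize} give
\[
\ip{Gw,w}=\ip{Gv,v}+2\ip{Lv,\Psi[a]}=2(\re a)\,c_1'+2(\im a)\,c_i'+O(bN^2),
\]
where $c_1$ and $c_i$ correspond to $\sigma=1$ and $\sigma=i$. Now \eqref{young} gives \eqref{Gb}.

\step5 \emph{Mass and energy.}
By Hardy's inequality and \eqref{asize},
\begin{equation}\label{Pb}
\int\big(|P|+b^{-1}|\partial_sP|\big)|w|^2\,dx\les b\|w\|_{L^2}^2+(\ell^{-1}+b\ell)D^2\les b\cN^2.
\end{equation}
Put $Q=\ip{(L-P)w,w}$. Then
\begin{align*}
\frac d{ds}\|w\|_{L^2}^2&=\ip{(iV-Vi)w,w}+O(bN^2),\\
\frac{dQ}{ds}&=-\ip{(\partial_sV+\partial_sP)w,w}-2\ip{Lv-Pw,iF}=-\ip{(\partial_sV)w,w}+O(b^2N^2).
\end{align*}
By \eqref{Gb}, on $I$,
\[
\|w\|_{L^2}^2+b^{-1}|Q|\les\cN(s_0)^2+(\delta+\ell^{-1})N^2.
\]
For small $b$, \eqref{coer} and \eqref{Pb} give $D^2\les|Q|+b\|w\|_{L^2}^2+p_+^2+p_-^2$. Hence
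\[
\sup_I\cN^2\les\cN(s_0)^2+b^{-1}\sup_I(p_+^2+p_-^2)+(\delta+\ell^{-1})N^2.
\]
Choosing $\delta$ and $b_0$ small completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{P3}}
We return to the original variables, with $\ell=\log(1/\eps)$.

\step1 \emph{Localisation.}
On $\R$, the function $\chi w$ solves
\[
i\partial_t(\chi w)=(L_\zeta-P)\chi w+F^\flat,\qquad P=\mathbf 1_{|x|<2}\big(f'(U)-V_\zeta\big),\qquad F^\flat=\chi F+\cJ^*w.
\]
By Lemma \ref{lemJ}, $\|F^\flat\|_{H^{1/4}}\les\|F\|_{H^{1/4}}+\|w\|_{L^2}$. By \eqref{adm2} and \eqref{sharp}, $|\partial_t^k(z+q)|\les\nu^{k+1}\eps\ell+|x|$ for $k=0,1$. It follows that
\[
|P|+\nu^{-1}|\partial_tP|\les1+\eps\nu\ell\,|W_\zeta|.
\]

Starting from $t_1$, divide $[t_1,t_2]$ into intervals on which $\log\eps$ increases by $\delta/2$. The last one may be shorter. Let $I$ be one of them, and let $\eps_*,\nu_*$ be the values at its left endpoint $t_*$. Since $\nu'=o(\nu^2)$, we have $\nu=(1+o(1))\nu_*$ on $I$ and $|I|\le\delta/\nu_*$ when $t_2$ is small.

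The rescaled function $\eps_*(\chi w)(t_*+\eps_*^2s,\eps_*^4x)$ satisfies the hypotheses of Lemma \ref{block}, with path $\zeta/\eps_*$ and $b=\eps_*^2\nu_*$. Here $\log(1/b)\sim\ell$, and $C_1$ does not depend on $I$ or on $\delta\le1$. Take $\delta$ from that lemma, and put $\cN=\|\chi w\|_{L^2}+\nu^{-1/2}D(\chi w)$. Scaling back gives
\begin{equation}\label{oneblock}
\sup_I\cN\le C_3\Big(\cN(t_*)+\sup_I\big(|p_+|+|p_-|+\nu^{-1}\|F^\flat\|_{H^{1/4}}\big)\Big).
\end{equation}
Choose $m_0>0$ with $C_3e^{-m_0\delta/2}\le\frac12$.

\step2 \emph{Proof of \eqref{lin1}.}
Fix $m\ge m_0$, and write $[\varphi]=\sup_{[t_1,t_2]}\eps^{-m}|\varphi|$. Put
\[
X=\big[\|w\|_{L^2}\big],\qquad \mathsf F=\big[\|F\|_{H^{1/4}}\big]+\eps(t_2)^{-m}|p_+(t_2)|.
\]
Below, $o(1)$ refers to $t_2\to0$ with $m$ fixed, uniformly in $t_1$.

We have $L_\zeta Y_{\pm,\zeta}=\pm i\lambda_0|\zeta|^{-2}Y_{\pm,\zeta}$ and $\|Y_{\pm,\zeta}\|_{L^2}+\nu^{-1}\|\partial_tY_{\pm,\zeta}\|_{L^2}\les\eps^{-1}$. Since $|P|\les\nu\ell$,
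\begin{equation}\label{pode}
\big|p_\pm'\mp\lambda_0|\zeta|^{-2}p_\pm\big|\les\eps^{-1}\big(\nu\ell\|w\|_{L^2}+\|F\|_{L^2}\big).
\end{equation}
For small $t_2$ we have $m\nu\le\frac12\lambda_0|\zeta|^{-2}$, and $\eps\nu\ell=o(1)$. Integrating the inequality for $p_+$ backwards from $t_2$ gives $[p_+]\les\mathsf F+o(1)X$.

After rescaling, $\chi^2Y_{+,\zeta}$ converges to $Y_+$ in $H^1$ as $\zeta\to0$, and $\ip{iY_+,Y_-}\ne0$. So the initial condition in \eqref{lin} implies
\[
\|w(t_1)\|_{L^2}+\cN(t_1)+|p_-(t_1)|\les|p_+(t_1)|.
\]
Integrating \eqref{pode} for $p_-$ forwards now gives $[p_-]\les\mathsf F+o(1)X$. By the choice of $m_0$, iterating \eqref{oneblock} gives $[\cN]\les_m\mathsf F+o(1)X$.

Finally, $U$ is bounded on the support of $1-\chi$. By Lemma \ref{lemJ},
\[
\|(1-\chi)w(t)\|_{L^2}\les\|w(t_1)\|_{L^2}+\int_{t_1}^t\big(\|w\|_{L^2}+\|F\|_{L^2}\big)\,dt'.
\]
Altogether $X\les_m\mathsf F+o(1)X$. This proves \eqref{lin1} when $T_m$ is small.

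\step3 \emph{Proof of \eqref{lin2}.}
By density we may assume that $F$ is smooth. Put
\[
X_k=\|w\|_{H^{k+1/4}},\qquad E_k=\ip{(A-f'(U))\partial_x^kw,\partial_x^kw}.
\]
Each derivative of $U$ is bounded by a power of $\eps^{-1}$. Hence
\[
\big|E_k-\|D_x^{1/4}\partial_x^kw\|_{L^2}^2\big|\les\eps^{-2}\|w\|_{H^k}^2.
\]
With $F_k=\partial_x^kF-[\partial_x^k,f'(U)]w$, the equation gives
\[
E_k'=-\ip{(\partial_tf'(U))\partial_x^kw,\partial_x^kw}-2\ip{(A-f'(U))\partial_x^kw,iF_k}.
\]
The commutator has order $k-1$, so
\[
|E_k'|\les\eps^{-C}X_k\big(\|w\|_{H^k}+\|F\|_{H^{k+1/4}}\big).
\]
By interpolation, for $n_k$ large and any $\vartheta>0$,
\[
\eps^{-C}\|w\|_{H^k}\le\vartheta X_k+C_\vartheta\,\eps^{-n_k}\|w\|_{L^2}.
\]
The initial condition gives $X_k(t_1)\les\eps(t_1)^{-4k-1}\|w(t_1)\|_{L^2}$. Integrating the inequality for $E_k$ and taking $\vartheta$ small yields \eqref{lin2}. \qed

\end{document}
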